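# Log discrepancies along an infinite sequence of flips

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose there is an infinite sequence of flips of projective ℚ-factorial klt pairs of dimension $d$. We show that the log discrepancy of some fixed divisor increases infinitely often, and that the least limit $\alpha$ arising in this way is at most $\lfloor (d-1)/2\rfloor$. Below any level smaller than $\alpha+1$, the late flips change the log discrepancies of only finitely many divisors. Termination therefore needs the ACC for minimal log discrepancies only for singularities with boundedly many almost minimal divisors.

## 1. Introduction

**Main results of this paper.** The ground field is $\mathbb C$, and boundaries have real coefficients.

Birkar and Hu [3] constructed good minimal models for lc pairs whose lc centres are not mapped into a certain augmented base locus. For rational boundaries that restriction has since been removed [14][15]. What remains open is whether *every* minimal model program stops. This is known for klt pairs of general type or with big boundary [6], for lc pairs whose boundary contains an ample divisor [7], and in dimension four [16]. See [18] for dimension five.

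Shokurov [17] derived termination from two conjectures on minimal log discrepancies: lower semicontinuity and the ascending chain condition (ACC). Landi [11] has now proved the first.

We do not prove termination. We prove an unconditional theorem, in every dimension, on the shape of a hypothetical counterexample, and we deduce that only a narrow case of the ACC is needed.

Let
$$(X_0,B_0)\dashrightarrow (X_1,B_1)\dashrightarrow\cdots \tag{$*$}$$
be an infinite sequence of flips of projective ℚ-factorial klt pairs of dimension $d$. For a prime divisor $E$ over $X_0$ put
$$a_i(E)=a(E,X_i,B_i),\qquad a_\infty(E)=\lim a_i(E)\in(0,\infty].$$
The $i$-th flip *moves* $E$ if $a_i(E)<a_{i+1}(E)$. We call $E$ *drifting* if infinitely many flips move it. Put
$$\alpha=\inf\{a_\infty(E)\mid E\text{ is drifting}\},$$
where $\inf\emptyset=\infty$.

**Theorem 1.1.** *For any sequence $(*)$ the following hold.*

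1. *For each real $\beta<\alpha+1$, the set $\mathcal D_\beta$ of drifting divisors with $a_\infty\le\beta$ is finite. For $i\gg0$, every divisor $E$ which is moved by the $i$-th flip and has $a_i(E)\le\beta$ lies in $\mathcal D_\beta$.*
2. *For $i\gg0$, the flipping and flipped loci have codimension at least $\alpha+1$.*
3. *The infimum $\alpha$ is attained, and $\alpha\le\lfloor (d-1)/2\rfloor$.*

Thus finiteness persists for almost a full unit above the level at which the ACC fails. To use this, fix a finite set $I\subset[0,1)$, real numbers $\epsilon,\delta>0$, and an integer $N$. Let $\mathcal A(d,I,\epsilon,\delta,N)$ be the set of numbers
$$m=\operatorname{mld}(\eta_V,X,B)<\lfloor (d-1)/2\rfloor$$
where

- $(X,B)$ is a projective ℚ-factorial $\epsilon$-lc pair of dimension $d$ with coefficients in $I$,
- $V\subsetneq X$ is a subvariety, and
- at most $N$ prime divisors with centre contained in $V$ have log discrepancy at most $m+\delta$.

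Consider the following statement.

**(A$_d$)** *For all $I$ and $\epsilon$ there is $\delta\in(0,1)$ such that $\mathcal A(d,I,\epsilon,\delta,N)$ satisfies the ACC for every $N$.*

**Corollary 1.2.** *Statement* (A$_d$) *implies termination of flips for projective ℚ-factorial klt pairs of dimension $d$. If* (A$_e$) *holds for all $e\le d$, then flips terminate for projective lc pairs of dimension $d$.*

The next consequence is unconditional.

**Corollary 1.3.** *Suppose that in $(*)$ every exceptional divisor over $X_0$ has log discrepancy at least $\mu$. Then, for $i\gg0$, the flipping and flipped loci have codimension greater than $\mu+1$.*

With $\mu=1$, flips of canonical pairs are eventually isomorphisms in codimension two, in any dimension. With $\mu=2$ we recover the codimension three theorem of [19].

**Sketch of the proof of Theorem 1.1.** We raise the level $\beta$ one unit at a time. Suppose no divisor of log discrepancy at most $\beta-1$ is ever moved, but infinitely many of log discrepancy at most $\beta$ are. Their centres accumulate to a subvariety $S$ whose minimal log discrepancy is at most $\beta-1$. So every flip is an isomorphism at the generic point of $S$.

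If a flipped locus meets the transform of $S$ in small codimension, semicontinuity produces a moved divisor of small log discrepancy. We apply semicontinuity on a local cover which has bounded Cartier index and is étale over the generic point of $S$. This puts the log discrepancy in a fixed finite set, however large the index of the flipped variety may be. It follows that such meetings happen only finitely often. Counting cycle classes on $S$ then gives a contradiction.

The combination of semicontinuity and cycle classes is due to Shokurov [17]; see also [1]. The cover takes the place of the ACC in his argument. Proposition 3.2 is in the spirit of the echoes of [1] and of the stabilisation argument in [5, Section 3], which follows earlier work of OpenAI.

**Organization of the paper.** Section 2 fixes notation and states the results we quote. Section 3 proves two facts about a single pair. Section 4 contains the inductive step. Section 5 proves the theorem and its corollaries, and ends with an example.

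## 2. Preliminaries

### 2.1. Divisors and log discrepancies

We follow [10] for singularities of pairs, except that $a(E,X,B)$ denotes the log discrepancy. Subvarieties are irreducible, and the empty set has dimension $-1$. A pair is $\epsilon$-lc if all its log discrepancies are at least $\epsilon$.

For a klt pair and a subvariety $V\subsetneq X$, $\operatorname{mld}(\eta_V,X,B)$ is the least log discrepancy of a divisor with centre $V$. We put $\operatorname{mld}(\eta_X,X,B)=0$.

Let $W$ be smooth, and let $x_1,\dots,x_q$ be regular parameters at the generic point of the centre $C$ of $E$. Since simple normal crossing pairs are lc, $a(E,W,0)\ge\sum\operatorname{ord}_E x_j$. Hence
$$a(E,W,0)\ge\operatorname{codim}_W C,\qquad a(E,W,T)\ge\operatorname{codim}_T C \tag{2.1}$$
for any prime divisor $T\supseteq C$ which is smooth at the generic point of $C$.

### 2.2. Flips

Let $F_i\subset X_i$ and $F_i^+\subset X_{i+1}$ be the flipping and flipped loci of $(*)$. The flip identifies their complements. For every $E$ we have $a_i(E)\le a_{i+1}(E)$, and the following are equivalent [10, Lemma 3.38]:

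- the $i$-th flip moves $E$;
- the centre of $E$ on $X_i$ lies in $F_i$;
- the centre of $E$ on $X_{i+1}$ lies in $F_i^+$.

In particular, all the pairs in $(*)$ are $\epsilon$-lc for a single $\epsilon>0$. By [9, Lemma 5-1-17],
$$\dim F_i+\dim F_i^+\ge d-1. \tag{2.2}$$

### 2.3. Semicontinuity

By Landi's theorem [11], for a klt pair $(X,B)$ the function $x\mapsto\operatorname{mld}(x,X,B)$ on closed points is lower semicontinuous. At a general closed point $x$ of a subvariety $V$ its value is $\operatorname{mld}(\eta_V,X,B)+\dim V$ [2]. So for subvarieties $V\subseteq S\subseteq X$,
$$\operatorname{mld}(\eta_V,X,B)\le\operatorname{mld}(\eta_S,X,B)+\operatorname{codim}_S V. \tag{2.3}$$

We use this only when $K_X$ is ℚ-Cartier and $B$ is a positive combination of effective Cartier divisors. In that case the inequality for real coefficients follows from the rational case, because both sides are continuous in the coefficients.

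### 2.4. Discreteness

Fix positive integers $d,\ell$ and a finite set $J\subset\mathbb R_{\ge0}$. Consider all lc pairs $(X,\sum c_jC_j)$ of dimension $d$ with $\ell K_X$ Cartier, $C_j$ effective Cartier, and $c_j\in J$. Nakamura [13, Theorem 1.2], extending Kawakita [8], proved that the set of all their log discrepancies has finitely many elements in each bounded interval.

## 3. Divisors of bounded log discrepancy

The first proposition refines (2.3). It assumes nothing about Cartier indices along $V$.

**Proposition 3.1.** *Fix positive integers $d,\ell$, a finite set $I\subset[0,1)$, and real numbers $\epsilon,\gamma>0$. There is a finite set $\Lambda\subset(0,\gamma]$ with the following property. Assume that*

- *$(X,B=\sum b_jB_j)$ is ℚ-factorial and $\epsilon$-lc of dimension $d$, with $B_j$ prime and $b_j\in I$,*
- *$V\subseteq S\subseteq X$ are subvarieties with $V\ne X$,*
- *$\ell K_X$ and all the $\ell B_j$ are Cartier at the generic point of $S$, and*
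- *$\operatorname{mld}(\eta_S,X,B)+\operatorname{codim}_S V\le\gamma$.*

*Then some prime divisor $E$ with centre $V$ has $a(E,X,B)\in\Lambda$.*

*Proof.* Put $D_0=\ell K_X$ and $D_j=\ell B_j$ for $j\ge1$. Shrink $X$ around the generic point of $V$ so that $mD_j=\operatorname{div}(h_j)$ for some $m>0$ and rational functions $h_j$. Let $\pi\colon Y\to X$ be the normalization of $X$ in the field obtained by adjoining an $m$-th root of each $h_j$.

At a point where all the $D_j$ are Cartier, each $h_j$ is a unit times an $m$-th power, so $\pi$ is étale over that point. Thus $\pi$ is étale in codimension one and over the generic point of $S$.

The divisors $\pi^*D_j=\operatorname{div}(h_j^{1/m})$ are Cartier. Hence $\ell K_Y$ is Cartier, and
$$K_Y+B_Y=\pi^*(K_X+B),\qquad B_Y=\sum_{j\ge1}\frac{b_j}{\ell}\,\pi^*D_j .$$
The pair $(Y,B_Y)$ is klt. By 2.4, its log discrepancies in $(0,\gamma]$ lie in a finite set $\Lambda'\subset(0,\gamma]$ which depends only on $d,\ell,I,\gamma$.

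Choose a subvariety $S'\subseteq Y$ mapping onto $S$, and a subvariety $V'\subseteq S'$ mapping onto $V$. Since $\pi$ is étale at the generic point of $S'$, the minimal log discrepancies at $\eta_{S'}$ and $\eta_S$ agree. By (2.3) there is a prime divisor $E'$ with centre $V'$ and $a(E',Y,B_Y)\le\gamma$.

The restriction of $\operatorname{ord}_{E'}$ to $\mathbb C(X)$ is $e\cdot\operatorname{ord}_E$, for a positive integer $e$ and a prime divisor $E$ with centre $V$. The ramification formula [10, proof of Proposition 5.20] gives
$$a(E',Y,B_Y)=e\cdot a(E,X,B).$$
So $e\le\gamma/\epsilon$, and we can take
$$\Lambda=\{\lambda/e\mid\lambda\in\Lambda',\ e\in\mathbb Z,\ 1\le e\le\gamma/\epsilon\}.\qquad\square$$

We call a sequence of subvarieties of a variety $T$ *generic in $T$* if each proper closed subset of $T$ contains only finitely many of its terms. Terms equal to $T$ are allowed. Every sequence of subvarieties has a subsequence which is generic in some subvariety: take a minimal closed set containing infinitely many terms.

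**Proposition 3.2.** *Let $(X,B)$ be a projective klt pair, and let $E_1,E_2,\dots$ be distinct prime divisors over $X$ with $a(E_k,X,B)\le\gamma$. Let $V_k$ be the centre of $E_k$. After passing to a subsequence, there are a subvariety $S\subseteq X$ and an integer $c\ge1$ such that*

- *the $V_k$ are generic in $S$,*
- *$\dim V_k\ge\dim S-c$ for all $k$, and*
- *$\operatorname{mld}(\eta_S,X,B)+c\le\gamma$.*

*Proof.* On any smooth model $W\to X$, write $K_W+B_W$ for the pullback of $K_X+B$. Fix a log resolution $W_0$. We have $B_{W_0}\le(1-\theta)\Sigma$ for some $\theta\in(0,1)$ and some reduced simple normal crossing divisor $\Sigma$. Since $(W_0,\Sigma)$ is lc,
$$a(E_k,W_0,0)\le\gamma/\theta .$$

Consider all choices of a smooth projective birational model $W\to W_0$ together with a subsequence on which the positive integer $a(E_k,W,0)$ is constant. Fix a choice with the least constant. Passing to a further subsequence, we can assume that the centres $C_k\subset W$ are generic in a subvariety $T$.

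Suppose $\operatorname{codim}_W T\ge2$. Take a smooth projective model $W'\to W$ which is the blowup of $T$ near the generic point of $T$. For all but finitely many $k$, the centre of $E_k$ on $W'$ lies in the exceptional divisor. So $a(E_k,W',0)<a(E_k,W,0)$, against our choice. Therefore $T=W$ or $T$ is a prime divisor.

Let $S$ be the image of $T$ in $X$. Since the $E_k$ are distinct, at most one $C_k$ equals $T$. After passing to a subsequence, $c=\operatorname{codim}_T C_k$ is a positive constant. By genericity we can also assume that, at the generic point of each $C_k$,

- $T$ is smooth,
- no component of $B_W$ other than $T$ is present, and
- $T\to S$ is flat.

The $V_k$ are generic in $S$, and flatness gives
$$\dim V_k\ge\dim C_k-(\dim T-\dim S)=\dim S-c .$$

If $T=W$, then $S=X$, and (2.1) gives $\gamma\ge a(E_k,W,0)\ge c$. If $T$ is a divisor, then (2.1) gives
$$\begin{aligned}\gamma\ge a(E_k,X,B)&=a(E_k,W,T)+a(T,X,B)\operatorname{ord}_{E_k}T\\&\ge c+\operatorname{mld}(\eta_S,X,B).\qquad\square\end{aligned}$$

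## 4. Preparations for the proof of Theorem 1.1

The following count is standard (cf. [17][1]).

**Lemma 4.1.** *Let $s\ge0$ be an integer. Let $S_i$ be projective varieties, with closed subsets $P_i\subset S_i$ and $P_i^+\subset S_{i+1}$ such that $S_i\setminus P_i\simeq S_{i+1}\setminus P_i^+$. If $\dim P_i^+<s$ for $i\gg0$, then $\dim P_i<s$ for $i\gg0$.*

*Proof.* Let $\rho(Y)$ be the dimension of the span of the $s$-dimensional subvarieties in the Borel–Moore group $H^{BM}_{2s}(Y,\mathbb Q)$. For $P\subset Y$ closed there is an exact sequence
$$H^{BM}_{2s}(P,\mathbb Q)\to H^{BM}_{2s}(Y,\mathbb Q)\to H^{BM}_{2s}(Y\setminus P,\mathbb Q).$$
The second map is onto on the spans of subvarieties, as one sees by taking closures. So for $i\gg0$,
$$\rho(S_{i+1})=\rho(S_{i+1}\setminus P_i^+)=\rho(S_i\setminus P_i)\le\rho(S_i).$$

If $\dim P_i\ge s$, then $P_i$ contains a subvariety of dimension $s$. Its class on the projective variety $S_i$ is nonzero, so the inequality is strict. This can happen only finitely often. $\square$

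**Lemma 4.2.** *Let $\beta\in\mathbb R$. Assume that no flip of $(*)$ moves a divisor with $a_0\le\beta-1$. Then only finitely many divisors with $a_0\le\beta$ are moved by the flips of $(*)$.*

*Proof.* Suppose otherwise. By 2.4, $a_0$ takes finitely many values in $(0,\beta]$. Let $\gamma$ be the least of them which is taken by infinitely many moved divisors $E_1,E_2,\dots$. Then the set $\mathcal F$ of moved divisors with $a_0<\gamma$ is finite.

Apply Proposition 3.2 to the $E_k$ on $(X_0,B_0)$. It gives a subvariety $S$ and an integer $c\ge1$. Let $V_k$ be the centre of $E_k$ on $X_0$, and put
$$s=\max\{\dim S-c,\,0\}.$$
Thus $\dim V_k\ge s$ for every $k$.

If $S\ne X_0$, then $S$ is the centre of a divisor with $a_0\le\gamma-c\le\beta-1$, and this divisor is never moved. So whether or not $S=X_0$, every flip is an isomorphism at the generic point of the transform of $S$. Let $S_i\subseteq X_i$ be that transform. Then
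$$\operatorname{mld}(\eta_{S_i},X_i,B_i)+c\le\gamma\quad\text{for all }i.$$

Choose $\ell$ so that $\ell K_{X_0}$ and $\ell$ times each component of $B_0$ are Cartier. The corresponding divisors on $X_i$ are Cartier at the generic point of $S_i$. Hence a single finite set $\Lambda\subset(0,\gamma]$ from Proposition 3.1 serves for all $i$.

We claim that $\dim(S_{i+1}\cap F_i^+)<s$ for $i\gg0$. Suppose this intersection has a component $V$ of dimension at least $s$. Then $V$ has codimension at most $c$ in $S_{i+1}$. Proposition 3.1 gives a divisor $E$ with centre $V$ and $a_{i+1}(E)\in\Lambda$. The $i$-th flip moves $E$, so
$$a_0(E)\le a_i(E)<a_{i+1}(E)\le\gamma ,$$
and therefore $E\in\mathcal F$. Since log discrepancies never decrease, a given element of $\mathcal F\times\Lambda$ arises in this way for at most one $i$. This proves the claim.

By Lemma 4.1 there is $n$ such that
$$\dim(S_i\cap F_i)<s\quad\text{for all }i\ge n. \tag{4.1}$$

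The flips of index less than $n$ are isomorphisms on a neighbourhood of the generic point of $S$. The $V_k$ are generic in $S$, so this neighbourhood contains the generic point of $V_k$ for $k\gg0$. Fix such a $k$, and let $i$ be the index of the first flip which moves $E_k$. Then $i\ge n$.

The map $X_0\dashrightarrow X_i$ is an isomorphism at the generic point of $V_k$. So the centre of $E_k$ on $X_i$ lies in $S_i$ and has dimension $\dim V_k\ge s$. It also lies in $F_i$. This contradicts (4.1). $\square$

## 5. Proof of main results

*Proof of Theorem 1.1.* For now $\alpha$ may be infinite. For a real number $\beta$ consider the statement

> (P$_\beta$) For some $n$, only finitely many divisors with $a_n\le\beta$ are moved by flips of index at least $n$.

It holds trivially when $\beta\le0$.

Assume (P$_\beta$). The finite set in question can only shrink as $n$ grows. A member which is not drifting eventually leaves it, and so does a member with $a_\infty>\beta$. Every element of $\mathcal D_\beta$ stays in it. Hence for $n\gg0$ the set equals $\mathcal D_\beta$. This is assertion (1) for $\beta$.

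If moreover $\beta<\alpha$, then $\mathcal D_\beta$ is empty. Lemma 4.2, applied to the sequence starting at $X_n$, then gives (P$_{\beta+1}$). By induction (P$_\beta$) holds for all real $\beta<\alpha+1$, which proves (1).

Next let $c$ be a positive integer with $c<\alpha+1$. Take the set $\Lambda$ of Proposition 3.1 for $\ell=1$ and $\gamma=c$. We apply that proposition with $S$ equal to the whole variety.

- If $F_i$ has a component of codimension at most $c$, the $i$-th flip moves a divisor $E$ with $a_i(E)\in\Lambda$.
- If $F_i^+$ has such a component, it moves a divisor $E$ with $a_{i+1}(E)\in\Lambda$.

In both cases $a_i(E)\le c$, so $E\in\mathcal D_c$ when $i\gg0$. The log discrepancy of a given divisor reaches a given value at most once and leaves it at most once. Since $\mathcal D_c\times\Lambda$ is finite, both loci have codimension greater than $c$ for $i\gg0$.

If $\alpha$ were infinite we could take $c=d$, which is absurd. So $\alpha$ is finite. Taking $c=\lceil\alpha\rceil$ proves (2).

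By (2.2), one of the two loci has codimension at most $\lfloor(d+1)/2\rfloor$. So (2) gives $\alpha\le\lfloor(d-1)/2\rfloor$. The infimum is attained because $\mathcal D_{\alpha+1/2}$ is finite and non-empty. $\square$

*Proof of Corollary 1.2.* Assume (A$_d$), and suppose that a sequence $(*)$ exists. Let $I$ be the set of coefficients of $B_0$. Choose $\epsilon$ as in 2.2 and $\delta$ as in (A$_d$). Put $\mathcal D=\mathcal D_{\alpha+\delta}$ and $N=|\mathcal D|$.

Pick a drifting divisor $E$ with $a_\infty(E)=\alpha$. For each $i$ such that the $i$-th flip moves $E$, let $V_i\subseteq F_i$ be the centre of $E$ on $X_i$. Then
$$m_i:=\operatorname{mld}(\eta_{V_i},X_i,B_i)\le a_i(E)<\alpha\le\lfloor(d-1)/2\rfloor .$$

The $i$-th flip moves every divisor with centre contained in $V_i$. So for $i\gg0$, those with $a_i\le m_i+\delta$ belong to $\mathcal D$. Hence $m_i\in\mathcal A(d,I,\epsilon,\delta,N)$.

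A single divisor $E'\in\mathcal D$ computes $m_i$ for infinitely many of these $i$. Each of the corresponding flips moves $E'$, so these $m_i$ strictly increase. This contradicts (A$_d$).

For the second assertion we use the usual reduction, by induction on $d$. An infinite sequence of lc flips lifts to an infinite LMMP on a ℚ-factorial dlt pair [7, Lemma 2.2]. After finitely many steps this LMMP consists of flips. By the inductive hypothesis and special termination [4, Theorem 4.2.1], these flips eventually avoid the reduced part of the boundary. Removing that part leaves an infinite sequence of klt flips, which has been excluded. $\square$

*Proof of Corollary 1.3.* Flips are small, so a drifting divisor $E$ is exceptional over $X_0$. Hence $a_\infty(E)>a_0(E)\ge\mu$. Since $\alpha$ is attained, $\alpha>\mu$. Now apply Theorem 1.1(2). $\square$

One might try to prove (A$_d$) by bounding local volumes from below, since such a bound controls Cartier indices. The next example shows that having few almost minimal divisors does not give such a bound.

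**Example 5.1.** Let $G\subset SL_2(\mathbb C)$ be the binary dihedral group of order $4n$. Let $\chi\colon G\to\{\pm1\}$ be the character whose kernel is the diagonal subgroup. Let $G$ act on $\mathbb C^2\oplus\mathbb C^4$ by the given representation on the first summand and by $\chi$ on the second. The quotient $X$ is ℚ-factorial, Gorenstein and canonical. Its local volume at the origin is $6^6/4n$ [12], which tends to zero with $1/n$.

Let $E$ be a divisor with centre the origin. Extend $\operatorname{ord}_E$ to a valuation $w$ on $\mathbb C^6$, with ramification index $e$. Let $g$ be the generator of the inertia group which acts on the cotangent line of the valuation ring by $\exp(2\pi\sqrt{-1}/e)$. Choose eigencoordinates $x_j$ for $g$, with eigenvalues $\exp(2\pi\sqrt{-1}\theta_j)$ and $0<\theta_j\le1$. Then $w(x_j)\in\theta_j+\mathbb Z_{\ge0}$, so
$$a(E,X,0)\ge\sum w(x_j)\ge\sum\theta_j .$$
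Equality holds throughout exactly for the monomial valuation with weights $\theta_j$.

If $\chi(g)=1$, the last sum is at least $5$. If $\chi(g)=-1$, it equals $3$, and these elements form two conjugacy classes. All log discrepancies on $X$ are integers. So the minimal log discrepancy at the origin is $3$, and for every $n$ at most two divisors centred there have log discrepancy less than $4$.
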